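# Displacement estimates for isotropic random walk in random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random walk in a uniformly elliptic i.i.d. environment on $\mathbb Z^d$, $d\ge2$, whose law is invariant under the symmetries of the lattice. The disorder may be arbitrarily strong. We prove that in $n$ steps the walk travels a distance at most $n^{\nu_d+o(1)}$, where
$$\nu_d=\min\Big\{\frac34,\ \frac12+\frac1d\Big\},$$
with a tail bound of Varopoulos–Carne type. In this generality the previously known bound was $o(n)$. As a corollary, the speed produced by a small perturbation of such an environment obeys a Hölder bound. The main tool is a comparison of quenched and annealed hitting probabilities that requires neither regeneration times nor weak disorder.

## 1. Introduction

### 1.1. Background

Fix $d\ge2$ and $\eta>0$. An *environment* $\omega$ assigns to each $x\in\mathbb Z^d$ a probability vector $\omega(x,\cdot)$ on $\{\pm e_1,\dots,\pm e_d\}$, all of whose entries are at least $\eta$. The *quenched law* $P^x_\omega$ is the law of the Markov chain $\{X_n\}$ that starts at $x$ and moves from $z$ to $z+e$ with probability $\omega(z,e)$.

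The environment has a product law $P=Q^{\mathbb Z^d}$, with expectation $E$. The *annealed law* is $\mathbb P=\int P^0_\omega\,dP$.

**Definition 1.** A *symmetry* is a signed permutation of the coordinates. The law $P$ is *isotropic* if $Q$ is invariant under all symmetries.

Isotropy concerns the law only. The individual environments have local drifts, are in general not reversible, and may contain traps of every depth.

### 1.2. The ballistic case

A good deal is known when the walk has nonzero speed. Its path then splits into independent pieces at regeneration times [21]. Berger [2] used this structure to compare quenched and annealed exit distributions. He deduced, for $d\ge4$ and under a ballisticity condition, that a linear slowdown has probability at most $\exp(-(\log n)^{d-o(1)})$. Peretz [18] treated $d=3$.

The usual ballisticity conditions are equivalent [3, 11]. Recent preprints of OpenAI prove the directional zero–one law [16] and show that directional transience implies ballisticity [17].

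None of these results says how far a walk of speed zero can travel.

### 1.3. Main goal

Our purpose is to bound the displacement in the standard class of zero-speed models, the isotropic ones, without restricting the strength of the disorder.

### 1.4. Known results in the isotropic case

Diffusive behavior is predicted for $d\ge3$, and at most logarithmic corrections for $d=2$ [10]. Bricmont and Kupiainen [7] proved diffusivity for $d\ge3$ when the environment is a small perturbation of simple random walk. Related perturbative results are in [20, 6, 1].

At strong disorder, the proofs of diffusivity rely on special structure. Examples are vanishing local drift [13] and the presence of at least five coordinates that move as an ordinary random walk [5].

For a general isotropic law, Varadhan [22] proved an annealed large deviation principle whose zero set is a point or a segment. By isotropy this set is $\{0\}$. Hence $\mathbb P(\|X_n\|\ge sn)$ decays exponentially for each $s>0$, at a rate for which the proof gives no estimate. To our knowledge, no bound better than $o(n)$ was available in any dimension $d\ge2$. For reversible chains the Varopoulos–Carne inequality [8] gives an almost diffusive bound, but it does not apply here.

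### 1.5. Main results

**Theorem 1.1.** *Let $d\ge2$, let $P$ be isotropic, and let $\nu_d<\nu<1$. There are constants $C,c>0$, depending only on $d,\eta,\nu$, such that for all $n\ge1$ and $\lambda>0$,*
$$\mathbb P\Big(\max_{k\le n}\|X_k\|\ge\lambda n^\nu\Big)\le C\exp\big(-c\lambda^{1/(1-\nu)}\big).\tag{1.1}$$

At $\nu=\frac12$, (1.1) would be the Gaussian bound. Taking $\lambda=sn^{1-\nu}$ shows that the annealed rate function is at least $c\|x\|^{1/(1-\nu)}$.

**Corollary 1.2.** *Under the same assumptions, the following hold for $P$-almost every $\omega$.*

1. *$P^0_\omega$-almost surely, $\max_{k\le n}\|X_k\|\le n^{\nu_d+o(1)}$.*
2. *Let $\delta>0$, and let $\omega'$ be any environment with $|\omega'(x,e)-\omega(x,e)|\le\delta$ for all $x,e$. Then, $P^0_{\omega'}$-almost surely,*
$$\limsup_{n\to\infty}\frac{\|X_n\|}{n}\le C\delta^{2(1-\nu)}.$$

### 1.6. Remark about the exponent

The exponent $\nu_d$ tends to the predicted value $\frac12$ as $d\to\infty$, but we do not reach $\frac12$ in any fixed dimension. We prove no lower bound on the displacement.

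The value $\nu_d$ comes from the following comparison. Suppose that in $n$ steps the walk travels a distance $L$ and visits $R$ sites. The expected number of starting points from which a given set is hit turns out to be concentrated once it exceeds $R\sqrt n$. On the other hand, two transversal trajectories meet for roughly $\max\{L^2,LR^{1-1/d}\}$ relative positions or more. Since $R\le n$, the second number exceeds the first when $L\gg n^{\nu_d}$. In that regime we show that the walk forgets its past on entering new territory. This forces diffusive scaling, and gives a contradiction.

### 1.7. Structure of the paper

In Section 2 we reduce the main results to Proposition 2.2. Section 3 contains the concentration estimates, which hold for every i.i.d. law. In Section 4 we fix the scales and prove two preliminary lemmas. In Section 5 we construct many paths on which a given exit probability is almost constant. In Section 6 we show that a walk entering new territory meets these paths. Section 7 completes the proof.

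Comparing quenched and annealed probabilities by changing one site at a time goes back to Bolthausen and Sznitman [4], and is central in [2]. We replace their martingale argument by the inequality of O'Donnell, Saks, Schramm and Servedio [14]. Its combination with a square-root bound on influences appears in other settings in [15, 9]. The one-site formulas in Lemma 3.1 are in the spirit of Kalikow [12]. We also use the Plünnecke–Ruzsa inequality [19].

### 1.8. Remark about notation

We write $\|\cdot\|$ for the $\ell^\infty$ norm, and diameters refer to this norm. Constants $C,c>0$ may change from line to line. They, and the meaning of "$n$ large", depend only on $d,\eta,\nu$.

Paths are nearest-neighbor paths, and we often identify a path with its set of sites. We write $T_S=\inf\{k\ge0:X_k\in S\}$. For an integer $j$, $T_j$ is the hitting time of $\{x:x_1=j\}$.

## 2. Walks with a backing

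For an integer $n\ge2$ put $\theta_n=1-1/n$. A *lifetime* $\zeta_n$ is a random variable, independent of everything else, that is at least $k$ with probability $\theta_n^k$. For $2\le m\le n$ we have $\theta_m=\theta_n^\lambda$ with $1\le\lambda\le2n/m$. Therefore
$$1-\theta_m^k\le\frac{2n}{m}\,(1-\theta_n^k),\qquad 0\le k\le\infty.\tag{2.1}$$

**Definition 2.** A *backing* is an arbitrary environment $\sigma$ on $\{x_1<0\}$. The *walk with backing $\sigma$* starts at $0$, uses $\sigma$ on $\{x_1<0\}$, and uses $\omega$ on $\{x_1\ge0\}$. Its annealed law is $\mathbb P^\sigma$. For integers $L\ge0$ let
$$a_n(L)=\sup_\sigma\mathbb P^\sigma(T_L\le\zeta_n),\qquad \xi(n)=\max\{L:a_n(L)\ge1/4\}.$$

Since $a_n(L)\le\theta_n^L$, we have $\xi(n)\le2n$.

**Lemma 2.1.** *If $P$ is isotropic, then for all $r>0$,*
$$\mathbb P\Big(\max_{k\le\zeta_n}\|X_k\|\ge r\Big)\le8d\cdot4^{-r/(\xi(n)+1)}.$$

*Proof.* Condition on the environment in $\{x_1<L\}$ and on the path up to $T_L$. What follows is a translate of a walk with a backing. Since the lifetime is memoryless, $a_n(L+L')\le a_n(L)a_n(L')$. Thus $a_n(j(\xi(n)+1))\le4^{-j}$. The law $\mathbb P$ is a mixture of laws $\mathbb P^\sigma$. Sum over the $2d$ directions. ∎

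The main technical statement is the following.

**Proposition 2.2.** *Under the assumptions of Theorem 1.1, $\xi(n)\le Cn^\nu$ for all $n\ge2$.*

*Proof of Theorem 1.1 assuming Proposition 2.2.* Let $r=\lambda n^\nu$. We may assume that $r\le n$. For every $m\ge2$, Lemma 2.1 gives
$$\mathbb P\Big(\max_{k\le n}\|X_k\|\ge r\Big)\le\theta_m^{-n}\,8d\cdot4^{-r/(\xi(m)+1)}\le8d\exp\Big(\frac{2n}{m}-\frac{cr}{m^\nu}\Big).$$
Take $m=\lceil(Kn/r)^{1/(1-\nu)}\rceil$ with $K$ a large constant. The exponent is then at most $-c\lambda^{1/(1-\nu)}$. ∎

*Proof of Corollary 1.2.* Part 1 follows from (1.1) and the Borel–Cantelli lemma. The same lemma and Markov's inequality show that, for almost every $\omega$, every rational $s>0$ and all large $n$,
$$P^0_\omega(\|X_n\|\ge sn)\le\exp(-cs^{1/(1-\nu)}n).$$
We have $\sum_e\omega'(x,e)^2/\omega(x,e)\le1+2d\delta^2/\eta$. By Cauchy–Schwarz, an event $A$ depending on the first $n$ steps satisfies
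$$P^0_{\omega'}(A)^2\le(1+2d\delta^2/\eta)^nP^0_\omega(A).$$
Take $s$ to be a large multiple of $\delta^{2(1-\nu)}$, and apply Borel–Cantelli again. ∎

## 3. Concentration estimates

Isotropy is not used in this section.

### 3.1. Changing one site

For each site $x$, let $\omega^x$ be an environment that agrees with $\omega$ outside $x$. A superscript $x$ on a function of the environment means that it is evaluated at $\omega^x$.

For $S\subseteq\mathbb Z^d$ and a fixed function $\psi:\mathbb Z^d\to[0,1]$, put
$$\mathcal H_S\psi(y)=E^y_\omega[\psi(X_{T_S});\,T_S\le\zeta_n].$$
Let $\chi(t)=t\log(1/t)$. This function is concave on $[0,1]$ and takes values in $[0,1]$.

**Lemma 3.1.** *Let $u=\mathcal H_S\psi$ or $u=\mathcal H_D\mathcal H_S\psi$, where $D,S\subseteq\mathbb Z^d$. For every $\omega$, every choice of the $\omega^x$, and every $y$,*
$$u^x(y)\le Cu(y),\qquad\sum_x|u^x(y)-u(y)|\le C\sqrt n\,\chi(u(y)).$$

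*Proof.* First let $u=\mathcal H_S\psi$, and write $\theta=\theta_n$. Only sites $x\notin S$ matter. Stop the walk at time $T_S\wedge\zeta_n$. Let $G$ be its Green function, and let $r(y)$ be its probability of visiting $x$. Let $u_0$ be the contribution to $u$ of the paths that avoid $x$.

Neither $r$ nor $u_0$ depends on $\omega(x,\cdot)$. We have $u(y)=u_0(y)+r(y)u(x)$, and
$$u(x)=\frac{\theta\sum_e\omega(x,e)u_0(x+e)}{\sum_e\omega(x,e)(1-\theta r(x+e))},\qquad G(y,x)=\frac{r(y)}{\sum_e\omega(x,e)(1-\theta r(x+e))}.$$
Each sum changes by a factor of at most $1/\eta$ when $\omega(x,\cdot)$ is changed. Hence $u^x\le\eta^{-2}u$ and $G^x(y,x)\le\eta^{-1}G(y,x)$.

Define
$$\bar u(x)=\sum_e\omega(x,e)u(x+e)=\frac{u(x)}\theta,\qquad \mathcal E(x)=\chi(\bar u(x))-\sum_e\omega(x,e)\chi(u(x+e)).$$
Pinsker's inequality gives $\sum_e\omega(x,e)|u(x+e)-\bar u(x)|\le\sqrt{2\bar u(x)\mathcal E(x)}$. The resolvent identity reads
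$$u^x(y)-u(y)=\theta\,G^x(y,x)\sum_e\big(\omega^x(x,e)-\omega(x,e)\big)\big(u(x+e)-\bar u(x)\big).$$
Therefore
$$|u^x(y)-u(y)|\le\eta^{-2}G(y,x)\sqrt{2u(x)\,\theta\mathcal E(x)}\le\eta^{-2}\sqrt n\,G(y,x)\Big(\theta\mathcal E(x)+\frac{u(x)}n\Big).$$
On the other hand, for $x\notin S$,
$$\chi(u(x))-\theta\sum_e\omega(x,e)\chi(u(x+e))=\theta\mathcal E(x)+u(x)\log\frac1\theta\ge\theta\mathcal E(x)+\frac{u(x)}n.$$
Multiply by $G(y,x)$ and sum over $x\notin S$. Since $\chi\ge0$, the left side sums to at most $\chi(u(y))$. This proves the first case.

Now let $u=\mathcal H_Dv$ with $v=\mathcal H_S\psi$. The bound $u^x\le Cu$ follows by applying the first case twice. Write
$$u^x-u=(\mathcal H^x_D-\mathcal H_D)v+\mathcal H_D^x(v^x-v).$$
The first term is covered by the first case. The second has absolute value at most $C\mathcal H_D|v^x-v|$. Its sum over $x$ is at most $C\sqrt n\,\mathcal H_D(\chi\circ v)$, which is at most $C\sqrt n\,\chi(u)$ by Jensen's inequality. ∎

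### 3.2. Sums of experiments

An *experiment* is a procedure with the following properties. It uses private randomness, independent of $\omega$. It queries the vectors $\omega(x,\cdot)$ one at a time, each choice depending on the earlier answers. Almost surely it stops and outputs a number $F\in[0,1]$.

A finite family of experiments has *load* at most $\mathcal R$ if, for each site $x$, their probabilities of querying $x$ sum to at most $\mathcal R$. In the next lemma $\omega^x$ is obtained by independently resampling the site $x$.

**Lemma 3.2.** *Let $Z(\omega)$ be the sum of the expected outputs, given $\omega$, of a family with load at most $\mathcal R$.*

1. *We have $\operatorname{Var}Z\le2\mathcal R\sum_xE(Z-Z^x)_+$.*
2. *If $\sum_x|Z-Z^x|\le\Lambda$ always holds, then $P(Z\le EZ-t)\le\exp(-t^2/(4\mathcal R\Lambda))$ for all $t>0$.*

*Proof.* We recall the argument of [14]. Consider one experiment, with output $F$. Suppose that it queries the distinct sites $x_1,\dots,x_\tau$. Let $\omega_j$ be $\omega$ with its values at $x_1,\dots,x_j$ replaced by those of an independent copy.

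The private randomness and the first $j$ answers determine whether there is another query, and where. Conditionally on them, $\omega_j$ has law $P$. In particular $\omega_\tau$ is independent of $F$. For every bounded function $f$ of the environment, telescoping gives
$$|\operatorname{Cov}(F,f)|=\big|E[F\,(f(\omega_0)-f(\omega_\tau))]\big|\le\sum_xP(x\text{ is queried})\,E|f-f^x|.$$
Sum over the experiments. Since $\omega$ and $\omega^x$ are exchangeable,
$$|\operatorname{Cov}(Z,f)|\le2\mathcal R\sum_xE(f-f^x)_+.$$
Taking $f=Z$ proves Part 1.

For Part 2 take $f=e^{-\lambda Z}$ with $\lambda\geq 0$. Then $(f-f^x)_+\le\lambda f|Z-Z^x|$, so
$$\frac{d}{d\lambda}\log Ee^{-\lambda(Z-EZ)}\le2\lambda\mathcal R\Lambda.$$
Integrate, and apply Markov's inequality with $\lambda=t/(2\mathcal R\Lambda)$. ∎

## 4. Preliminaries

### 4.1. Choice of scales

From now on $P$ is isotropic and $\nu\in(\nu_d,1)$ is fixed. We call $n$ *extremal* if
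$$\xi(n)\ge n^\nu\quad\text{and}\quad\xi(t)\le\xi(n)(t/n)^\nu\ \text{ for all }2\le t\le n.\tag{4.1}$$
We will show that there is $n_0=n_0(d,\eta,\nu)$ such that no $n>n_0$ is extremal. This implies Proposition 2.2. Indeed, if the maximum of $\xi(t)/t^\nu$ over $2\le t\le N$ exceeds $1$, it is attained at an extremal value, and so it is at most $2n_0$.

Assume, then, that $n$ is large and extremal. Fix an integer $B$ with $(2B-7)\nu>B$. This is possible because $\nu>\frac12$, and it implies $B>7$. Set
$$L=\xi(n),\qquad M=\lceil\log^2n\rceil,\qquad\epsilon=M^{-2B},\qquad\kappa=\frac{\nu-\nu_d}2,$$
$$\Delta=\lfloor L/M\rfloor,\qquad\ell=\lfloor L/M^B\rfloor,\qquad w=\lfloor\epsilon L\rfloor,\qquad m=\lfloor n/M^4\rfloor.$$

A quantity is *negligible* if it is at most $Ce^{-cM}$. It remains negligible when multiplied by $n^C$.

By (4.1), $\xi(t)+1\le2L\sqrt{t/n}$ for $2\le t\le n$. Lemma 2.1 therefore shows that
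$$\mathbb P\Big(\max_{k\le\zeta_t}\|X_k\|\ge\tfrac14ML\sqrt{t/n}\Big)\quad\text{is negligible.}\tag{4.2}$$
The same holds with $t$ in place of $\zeta_t$, since $\theta_t^t\ge\frac14$. By a union bound, it also holds for the displacement of a walk in $\omega$ started at any random site within distance $n^C$ of the origin.

In particular, such a walk with lifetime $\zeta_m$ moves less than $\Delta/3$, except with negligible probability.

### 4.2. Probes

**Lemma 4.1.** *There is a random backing $\sigma$, independent of $\omega$, with the following properties. Let $R$ be the expected number of sites in $\{x_1\ge0\}$ that the walk with backing $\sigma$ visits by time $\zeta_n$. Then $1\le R\le n$, and:*

1. *The walk reaches $\{x_1=4\Delta\}$ by time $\zeta_n$ with probability at least $1/5$.*
2. *The expected number of sites in $\{x_1\ge\Delta\}$ that it visits by time $\zeta_n$ is at least $R/2$.*

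*Proof.* Choose $\sigma_0$ with $\mathbb P^{\sigma_0}(T_L\le\zeta_n)\ge1/5$. Let $R_j$ be the expected number of sites in $\{x_1\ge j\Delta\}$ that this walk visits by time $\zeta_n$. For $j\le M$ we have $1/5\le R_j\le n$. Hence $R_{j+1}\ge R_j/2$ for some $j\le M-4$.

Condition on $T_{j\Delta}\le\zeta_n$, and move the origin to $X_{T_{j\Delta}}$. Let $\sigma$ be the environment behind the new origin. The environment ahead is i.i.d. and independent of $\sigma$. So the law of $\sigma$ has the required properties. ∎

We call the walk of Lemma 4.1, run for the lifetime $\zeta=\zeta_n$, the *basic probe*. From now on $X$ denotes this walk, unless it appears under $P^x_\omega$. We write $\mathbf P$ and $\mathbf E$ for probability and expectation over all the randomness.

For a symmetry $g$ and a site $y$, the *$(g,y)$-probe* is obtained by applying the map $x\mapsto y+gx$ to this construction. The *depth* of a site $x$ for this probe is $\langle x-y,ge_1\rangle$. The probe starts at $y$ and uses $\omega$ at nonnegative depths. At negative depths it uses its own copy of the transformed backing.

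By isotropy its annealed law is that of $y+gX$. Consequently, for fixed $g$, the simulations of the $(g,y)$-probes over any finite set of $y$ have load at most $R$.

### 4.3. Level functions

For a unit vector $e\in\mathbb Z^d$ and an integer $b$, let $\tau^e_b$ be the first time $k$ at which $\langle X_k-X_0,e\rangle=b$. Put $\tau^e_{-\infty}=\infty$.

**Definition 3.** Let $b\in[\ell,2\ell]$ be an integer, and let $a\in\{\ell,\infty\}$. The *level function* with parameters $(a,b)$ is the family
$$\phi^e(x)=\frac1{2w+1}\sum_{|s|\le w}P^x_\omega\big(\tau^e_{b+s}\le\zeta_m\wedge\tau^e_{-a+s}\big).$$
We abbreviate $\phi=\phi^{e_1}$.

Level functions are always computed in $\omega$, without any backing. The path of the $(g,y)$-probe, together with the values of $\phi^e$ along it, has the law of $y+gX$ together with the values of $\phi^{g^{-1}e}$ along $X$.

Fix a level function until the end of Section 6. Let
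$$N(r)=M^5\epsilon^{-2}(L/r)^2,\qquad\rho_0=\epsilon w,\qquad\rho=\lfloor\epsilon\Delta/N(\rho_0)\rfloor.$$
Then $M^{-C}L\le\rho\le\rho_0$ and $N(\rho)\le M^C$.

**Definition 4.** A probe is *$r$-regular* if $\zeta\le nM$ and $\{0,\dots,\zeta\}$ can be partitioned into at most $N(r)$ intervals with the following property. On every interval during which the probe visits a site of depth at least $\Delta/2$, its path has diameter at most $r$, and each $\phi^e$ varies by at most $3\epsilon$.

For a regular probe we use the lexicographically first such partition.

**Lemma 4.2.** *For $r\in\{\rho_0,\rho\}$, the probability that a probe is not $r$-regular is negligible.*

*Proof.* The event $\zeta>nM$ is negligible. Let $t=\lfloor n(r/ML)^2\rfloor$. By (4.2), the following holds except with negligible probability: from every time $j\le nM$ at which its depth is at least $\Delta/4$, the probe moves less than $r/4$ during the next $t$ steps.

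Divide time into at most $CM^3(L/r)^2$ windows of length $t$. On the event just described, a window that starts at depth below $\Delta/4$ does not reach depth $\Delta/2$.

Consider any other window, starting at a site $x$, and fix $e$. Define $f$ like $\phi^e$, but with the target hyperplanes placed relative to $x$ instead of relative to the starting point. Because of the average over $s$, we have $|f-\phi^e|\le r/(2w+1)\le\epsilon/2$ within distance $r$ of $x$.

In that region the quenched mean of $f$ after one step is $f/\theta_m\ge f$. So $f$ along the probe, stopped on leaving the region, is a $[0,1]$-valued submartingale.

Cut the window each time $f$ has moved by more than $\epsilon$ since the preceding cut. For a $[0,1]$-valued submartingale, the expected sum of squared increments between successive stopping times is at most $1$. Thus, from any cut, the conditional expected number of later cuts is at most $\epsilon^{-2}$. Iterating Markov's inequality shows that having more than $M\epsilon^{-2}$ cuts is negligible.

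Take the common refinement over all $e$. It has at most $N(r)$ intervals. ∎

### 4.4. Sums of paths

Let $\iota(x_1,x_2,\dots,x_d)=(x_1,-x_2,\dots,-x_d)$. For a finite path $\gamma$ define
$$W(\gamma)=\min_\pi\big(|\pi-\gamma|+|\pi-\iota\gamma|\big).$$
The minimum is over paths $\pi$ whose endpoints differ by at least $\rho$ in the first coordinate. The size of the difference set $\pi-\gamma$ is the number of translates of $\gamma$ that meet $\pi$. We put $W(\emptyset)=0$.

**Lemma 4.3.** *For every finite path $\gamma$,*
$$\max_gW(g\gamma)\ge c\rho\max\{|\gamma|^{1-1/d},\ \operatorname{diam}\gamma\}.$$

*Proof.* Suppose that paths $\pi_1,\dots,\pi_k$ in $\mathbb Z^k$ have displacement vectors $v_1,\dots,v_k$. We claim that
$$|\pi_1+\dots+\pi_k|\ge c\,|\det(v_1,\dots,v_k)|.\tag{4.3}$$
Assume that the determinant is nonzero. Interpolate the paths linearly and parametrize them by $[0,1]$. The map $(t_i)\mapsto\sum_i\pi_i(t_i)$ induces a map from $\mathbb R^k/\mathbb Z^k$ to $\mathbb R^k/\sum_i\mathbb Zv_i$. The induced map is homotopic to a linear homeomorphism, so it is onto. Hence the image in $\mathbb R^k$ has volume at least $|\det(v_i)|$. This image lies within distance $k$ of the lattice sumset, which proves (4.3).

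Write $\max_gW(g\gamma)=K|\gamma|$. For each coordinate $i$ there are two paths $\pi$ satisfying $|\pi-\gamma|\le K|\gamma|$ that differ by the reflection of all the other coordinates. The average of their displacement vectors is a multiple of $e_i$ of length at least $\rho$. By multilinearity of the determinant, we can select one path $\pi_i$ from each pair so that $|\det(v_i)|\ge\rho^d$.

The Plünnecke–Ruzsa inequality [19] concerns finite nonempty subsets of an abelian group. It states that if $|A+B_i|\le K|A|$ for $i=1,\dots,d$, then $|B_1+\dots+B_d|\le K^d|A|$. With $A=-\gamma$, it and (4.3) give $c\rho^d\le K^d|\gamma|$. This is the first bound.

For the second bound, choose $g$ so that a subpath of $g\gamma$ has displacement $\operatorname{diam}\gamma$ in the second coordinate. Project onto the first two coordinates. Form the determinant of the displacement of $\pi$ with that of this subpath, and also with that of its image under $\iota$. The two determinants differ by at least $2\rho\operatorname{diam}\gamma$. Apply (4.3) with $k=2$. ∎

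## 5. The auxiliary paths

A *crossing* is a path in $[-\rho,\rho]\times[-3n^2,3n^2]^{d-1}$ that joins the faces $x_1=-\rho$ and $x_1=\rho$. For a path $\gamma$, let $p_\omega(\gamma)$ be the product of its transition probabilities. Put
$$V=R\,n^{1/2+\kappa}.$$

**Proposition 5.1.** *There are a deterministic number $\bar\phi\in[0,1]$ and measures $\Pi_\omega$, on paths of at most $nM$ steps in $[-5n^2,5n^2]^d$, with the following properties.*

1. *Every path charged by $\Pi_\omega$ lies in $U_\omega=\{x:|x_1|\le2\rho,\ |\phi(x)-\bar\phi|\le9\epsilon\}$.*
2. *For every $\gamma$, $\Pi_\omega(\gamma)\le n^Cp_\omega(\gamma)$.*
3. *The expected total mass of $\Pi_\omega$ is at most $M^C\Delta n^{2(d-1)}$.*
4. *For every fixed crossing $\pi$, with probability at least $1-n^{-\kappa/2}$, the paths that meet $\pi$ have $\Pi_\omega$-mass at least $V$.*

The rest of this section proves the proposition.

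### 5.1. Choice of $\bar\phi$

We equip the basic probe with an independent random set $D\subseteq\{x_1\ge\Delta\}$. A fair coin selects one of two constructions.

- $D=\{x_1=j\}$, where $j$ is a uniform integer in $[\Delta,2\Delta)$.
- $D$ contains each site of $\{x_1\ge\Delta\}$ independently with probability $2^{-j}$, where $j$ is uniform in $\{1,\dots,M\}$.

Suppose that the probe is $\rho$-regular and that $T_D\le\zeta$. Let $\Gamma$ be its path from time $T_D$ to the end of the partition interval containing $T_D$. In all other cases let $\Gamma=\emptyset$. Write $N=N(\rho)$.

With probability at least $1/6$, the probe is regular and $T_{2\Delta}\le\zeta$. One interval then contains at least $\Delta/N$ consecutive times $T_j$ with $\Delta\le j<2\Delta$. Using the first construction, with conditional probability at least $c/N$ the time $T_D$ is in the first half of them. In that case $\operatorname{diam}\Gamma\ge c\Delta/N$.

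Next suppose that a regular probe visits exactly $r\ge1$ sites of $\{x_1\ge\Delta\}$. One interval contains the first visits to at least $r/N$ of these sites. Use the second construction, with $2r\le2^j<4r$. Given this $j$, each such first visit is the time $T_D$ with probability at least $1/(8r)$. Hence $|\Gamma|\ge r/(2N)$ with conditional probability at least $c/(MN)$. Here $r\le2nM$. By Lemma 4.1, the expectation of $r$ on the event of regularity is at least $R/3$.

Lemma 4.3 now gives
$$\sum_g\mathbf E\,W(g\Gamma)\ge M^{-C}L\max\{L,\ Rn^{-1/d}\}\ge M^{-C}R\,n^{1/2+2\kappa}.$$
The last inequality uses $L\ge n^\nu$, $R\le n$, and the definition of $\nu_d$.

Divide $[0,1]$ into intervals of length $\epsilon$. We obtain a symmetry $g$ and a number $\bar\phi$ such that
$$\mathbf E\Big[W(g\Gamma);\ \big|\phi^{g^{-1}e_1}(X_{T_D})-\bar\phi\big|\le\epsilon\Big]\ge8V.\tag{5.1}$$

Let $\mathcal F$ be the family of all $(g,y)$-probes and $(\iota g,y)$-probes with $\|y\|\le4n^2$. Each carries its own transformed copy of $D$. Note that $(\iota g)^{-1}e_1=g^{-1}e_1$.

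### 5.2. Visits to a fixed crossing

Let $k=M\epsilon^{-2}$. For $t\in[0,1]$, let $Y_t$ be binomial with parameters $k$ and $(1+t)/3$. Define $\psi(t)$ as the probability that
$$|3Y_t/k-1-\bar\phi|\le5\epsilon.$$
By Hoeffding's inequality, $\psi(t)\ge\frac12$ when $|t-\bar\phi|\le4\epsilon$, and $\psi(t)$ is negligible when $|t-\bar\phi|\ge6\epsilon$.

The logarithmic derivative in $t$ of each binomial probability has absolute value at most $k$. Therefore
$$(\psi(t)-\psi(t'))_+\le k\,|t-t'|\,\psi(t).\tag{5.2}$$

Fix a crossing $\pi$. For a probe in $\mathcal F$, consider its first visit to $\pi$ at or after time $T_D$. Let $q_\omega(z)$ be the probability, given $\omega$, that this visit occurs during its lifetime, at the site $z$, and at depth at least $\Delta/2$, summed over all probes in $\mathcal F$. Put
$$Z_\pi=\sum_{z\in\pi}q_\omega(z)\,\psi(\phi(z)).$$

**Lemma 5.2.** *We have $P(Z_\pi<2V)\le M^Cn^{-\kappa}$.*

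*Proof.* We first bound the mean. If the piece $y+g\Gamma$ meets $\pi$, the relevant visit occurs in the partition interval containing $T_D$. Its depth is then at least $\Delta-\rho$. On the event in (5.1), the value of $\phi$ at that visit is within $4\epsilon$ of $\bar\phi$.

There are $|\pi-g\Gamma|$ such values of $y$, and all of them satisfy $\|y\|\le4n^2$. The same applies to $\iota g$. Hence (5.1) gives $EZ_\pi\ge4V$.

We next realize $Z_\pi$ by experiments. Simulate a probe until the relevant visit, and output $0$ if there is none. If the visit occurs at $z$, perform $k$ independent trials, each with success probability $(1+\phi(z))/3$. Output the indicator used to define $\psi$.

Each trial needs at most one walk in $\omega$ from $z$, with lifetime $\zeta_m$. By (4.2), this walk stays at nonnegative depth except with negligible probability. Since $m\le n$, it can be coupled, up to that error, with an initial part of the continuation of the probe. The family therefore has load at most $CkR$.

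Finally we bound the effect of resampling one site. Write
$$Z_\pi-Z_\pi^x=\sum_z\big(q_\omega(z)-q_{\omega^x}(z)\big)\psi(\phi(z))+\sum_zq_{\omega^x}(z)\big(\psi(\phi(z))-\psi(\phi^x(z))\big).$$
In the first sum the payoff is held fixed. Given the backing and $D$, each probe contributes a function of the form treated in Lemma 3.1. Since $\chi(t)\le Mt+e^{-M}$, the absolute values of the first sum add up, over $x$, to at most $C\sqrt n\,(MZ_\pi+1)$.

For the second sum, Lemma 3.1 gives $q_{\omega^x}\le Cq_\omega$ and $\sum_x|\phi^x(z)-\phi(z)|\le C\sqrt n$. By (5.2), its positive parts add up to at most $Ck\sqrt n\,Z_\pi$.

Part 1 of Lemma 3.2 now gives $\operatorname{Var}Z_\pi\le M^CR\sqrt n\,EZ_\pi$. The lemma follows from Chebyshev's inequality. ∎

### 5.3. Definition of $\Pi_\omega$

Consider a $\rho$-regular probe in $\mathcal F$. Call one of its partition intervals *selected* if during it the probe visits a site $z$ of depth at least $\Delta/2$ with
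$$|z_1|\le\rho,\qquad|\phi(z)-\bar\phi|\le6\epsilon.$$
Let $\Pi_\omega(\gamma)$ be the expected number, given $\omega$, of selected intervals on which the path is exactly $\gamma$, summed over $\mathcal F$.

*Proof of Proposition 5.1.* Part 1 follows from Definition 4.

For Part 2, note that a selected path lies where its probe uses $\omega$. A probe makes on average at most $n$ visits to the initial site of $\gamma$. After each visit it follows $\gamma$ with probability at most $p_\omega(\gamma)$. There are at most $n^C$ probes.

For Part 3, a path of diameter at most $\rho$ meets $\{|x_1|\le\rho\}$ for at most $3\rho+1$ of its translates in direction $e_1$. By translation invariance, the expected mass is at most $CN\rho\,n^{2(d-1)}$.

For Part 4, consider the visits counted in $Z_\pi$. Those made by irregular probes, and those at sites with $|\phi-\bar\phi|>6\epsilon$, make a contribution of negligible expectation. Every other visit belongs to a selected interval whose path meets $\pi$. Apply Lemma 5.2 and Markov's inequality. ∎

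## 6. Level functions at first hitting times

**Proposition 6.1.** *For $e=e_1$ and for $e=-e_1$, with the same number $\bar\phi$,*
$$\sum_{j=\Delta}^{3\Delta}\mathbf E\big[|\phi^e(X_{T_j})-\bar\phi|;\ T_j\le\zeta\big]\le C\epsilon\Delta.$$

The idea is to show that a probe entering the slab $\{|x_1|\le2\rho\}$ hits $U_\omega$. Lemma 3.2 cannot be applied to $U_\omega$ directly, since this set depends on the environment. We use instead a union of relatively few auxiliary paths. The cost of choosing these paths is smaller than the gain from concentration.

*Proof.* We first take $e=e_1$. Let
$$\mathcal Y=\{y\in\mathbb Z^d:\ \Delta\le-y_1\le3\Delta,\ \ 0\le y_i<n^2\text{ for }i\ge2\},\qquad I=\frac{|\mathcal Y|}{R\sqrt n}.$$
Note that $I\ge\sqrt n$. We use the $(\mathrm{id},y)$-probes with $y\in\mathcal Y$.

*Step 1: a fixed set.* For a deterministic $S\subseteq\{|x_1|\le2\rho\}$, let $H_S(\omega)$ be the probability, given $\omega$, that $T_S\le\zeta\wedge T_{2\rho}$, summed over these probes. Put $\bar H(S)=EH_S$.

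The function $H_S$ does not depend on the environment in $S$. By Lemma 3.1, $\sum_x|H_S-H_S^x|\le C\sqrt n\,|\mathcal Y|$. The load is at most $R$. By Part 2 of Lemma 3.2, the event $A_S=\{H_S\le\bar H(S)-\epsilon|\mathcal Y|\}$ satisfies
$$P(A_S)\le\exp(-c\epsilon^2I).\tag{6.1}$$

*Step 2: a random set.* Let $J=\lceil n^{-\kappa/2}I\rceil$ and $\mu=n^{\kappa/4}|\mathcal Y|$. Suppose that the mass of $\Pi_\omega$ is at most $\mu$. Given $\omega$, sample $\gamma_1,\dots,\gamma_J$ independently from $\Pi_\omega/\mu$, assigning the remaining probability to the empty path. If the mass exceeds $\mu$, let all the paths be empty.

Let $S$ be the union of these paths. Then $S\subseteq U_\omega$.

We have $JV/\mu\ge n^{\kappa/4}$. Parts 3 and 4 of Proposition 5.1 therefore give, for every fixed crossing $\pi$,
$$\mathbf P(S\cap\pi=\emptyset)\le M^Cn^{-\kappa/4}+n^{-\kappa/2}+\exp(-n^{\kappa/4})\le\epsilon.\tag{6.2}$$

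The number $\bar H(S)$ can be computed using probes in an independent environment. A probe with $T_{2\rho}\le\zeta\le nM$ contains a crossing before time $T_{2\rho}$. Hence (6.2) implies
$$\mathbf E\,\bar H(S)\ge\sum_{y\in\mathcal Y}\mathbf P_y(T_{2\rho}\le\zeta)-2\epsilon|\mathcal Y|,\tag{6.3}$$
where $\mathbf P_y$ refers to the $(\mathrm{id},y)$-probe.

*Step 3: concentration for the random set.* Put $p_\omega(\emptyset)=1$. For deterministic paths $\gamma_1,\dots,\gamma_J$ with union $S'$, the product $\prod_ip_\omega(\gamma_i)$ depends only on the environment in $S'$. It is therefore independent of $A_{S'}$.

Also $\sum_\gamma p_\omega(\gamma)\le n^C$, where the sum is over all paths allowed in Proposition 5.1. Indeed, for each initial site and each length the sum is at most $1$. Part 2 of that proposition and (6.1) give
$$\mathbf P(\omega\in A_S)\le n^{CJ}\sum_{\gamma_1,\dots,\gamma_J}E\Big[\prod_ip_\omega(\gamma_i)\Big]P(A_{\gamma_1\cup\dots\cup\gamma_J})\le\exp(CJ\log n-c\epsilon^2I)\le\epsilon.$$
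Thus $\mathbf EH_S\ge\mathbf E\bar H(S)-2\epsilon|\mathcal Y|$.

*Step 4: conclusion.* We return to the basic probe. Let $E_j$ be the event that, at some time in
$$\mathcal T_j=[T_{j-2\rho},\ T_{j+2\rho}\wedge\zeta],$$
the probe visits a site where $|\phi-\bar\phi|\le9\epsilon$. Since $S\subseteq U_\omega$, Step 3, (6.3) and translation invariance give
$$\sum_{j=\Delta}^{3\Delta}\mathbf P(E_j)\ge\sum_{j=\Delta}^{3\Delta}\mathbf P(T_{j+2\rho}\le\zeta)-C\epsilon\Delta.$$
Now $E_j\subseteq\{T_{j-2\rho}\le\zeta\}$. Moreover, $T_{j-2\rho}\le\zeta<T_{j+2\rho}$ holds for at most $4\rho$ values of $j$. Consequently
$$\sum_{j=\Delta}^{3\Delta}\mathbf P(T_j\le\zeta,\ E_j^c)\le C\epsilon\Delta.$$

Suppose that the probe is $\rho_0$-regular. Each time belongs to at most $4\rho+1$ of the sets $\mathcal T_j$. So for all but $5\rho N(\rho_0)\le5\epsilon\Delta$ values of $j$, the set $\mathcal T_j$ lies in a single partition interval.

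For such a $j$, the events $E_j$ and $\{T_j\le\zeta\}$ together imply $|\phi(X_{T_j})-\bar\phi|\le12\epsilon$. With Lemma 4.2, this proves the assertion for $e=e_1$.

For $e=-e_1$, repeat the proof using the $(-\mathrm{id},y)$-probes with $y\in-\mathcal Y$. They enter the slab from the other side. The measure $\Pi_\omega$ and the number $\bar\phi$ are unchanged. The values of $\phi$ along these probes correspond to the values of $\phi^{-e_1}$ along the basic probe. ∎

## 7. Proof of the main result

*Proof of Proposition 2.2.* We derive a contradiction from the assumption that $n$ is large and extremal.

For a function $F$ of the environment and a site, put
$$\langle F\rangle=\frac{\sum_{j=\Delta}^{2\Delta}\mathbf E[F(X_{T_j});\,T_j\le\zeta]}{\sum_{j=\Delta}^{2\Delta}\mathbf P(T_j\le\zeta)}.$$
By Lemma 4.1 the denominator is at least $\Delta/5$. Write $\tau_b=\tau_b^{e_1}$, and define
$$\mathcal A_bF(x)=E^x_\omega[F(X_{\tau_b});\,\tau_b\le\zeta_m],\qquad h_b=\mathcal A_b1.$$

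By (4.2), a walk in $\omega$ from $X_{T_j}$ with lifetime $\zeta_m$ does not reach $\{x_1<0\}$, except with negligible probability. We may therefore replace it by the continuation of the probe, run with this shorter lifetime. Proposition 6.1 gives, for every level function,
$$\big\langle\mathcal A_b|\phi^{\pm e_1}-\bar\phi|\big\rangle\le C\epsilon,\qquad0\le b\le\Delta.\tag{7.1}$$

The event $T_{j+b}\le\zeta<T_{j+b'}$ holds for at most $b'-b$ values of $j$. The same replacement and (2.1) therefore give
$$\langle h_b-h_{b'}\rangle\le CM^5\,\frac{b'-b}L+C\epsilon,\qquad0\le b\le b'\le\Delta.\tag{7.2}$$

Let $\phi_1,\phi_2,\phi_3$ be the level functions with parameters $(\infty,\ell)$, $(\infty,2\ell-w)$ and $(\ell,\ell)$. Let $\alpha,\alpha',\beta$ be the corresponding numbers $\bar\phi$. We establish three inequalities between them.

First, $\phi_1\ge h_{\ell+w}$ and $h_0=1$. So (7.1) and (7.2) give
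$$1-\alpha\le CM^{5-B}.\tag{7.3}$$

Second, for $|s|\le w$, the Markov property gives
$$h_{2\ell+2w}=\mathcal A_{\ell+s}h_{\ell+2w-s}\le\mathcal A_{\ell+s}\phi_1.$$
Average over $s$ and use (7.1) twice. This yields $\langle h_{2\ell+2w}\rangle\le\alpha^2+C\epsilon$. Since $\phi_2\le h_{2\ell-2w}$, (7.2) now gives
$$\alpha'\le\alpha^2+CM^5\epsilon.\tag{7.4}$$

Third, let $p_s^+(x)$ and $p_s^-(x)$ be the probabilities that the first coordinate of the displacement from $x$ leaves $(s-\ell,s+\ell)$ by time $\zeta_m$, at the upper and at the lower end respectively. Their averages over $|s|\le w$ are $\phi_3^{e_1}$ and $\phi_3^{-e_1}$.

After an upper exit, the walk must move by $-2\ell$ to reach the lower end. Since $h_{-2\ell}\le\phi_2^{-e_1}$,
$$h_{s-\ell}\le p_s^-+\alpha'p_s^++\mathcal A_{\ell+s}|\phi_2^{-e_1}-\alpha'|.$$
The average of the left side over $s$ is $\phi_1^{-e_1}$. By (7.1),
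$$\alpha\le\beta(1+\alpha')+C\epsilon.\tag{7.5}$$

Combining (7.3), (7.4) and (7.5), and recalling that $\epsilon=M^{-2B}$, we obtain
$$1-2\beta\le\frac{(1-\alpha)^2}{1+\alpha^2}+CM^5\epsilon\le CM^{10}\epsilon.\tag{7.6}$$
The square in (7.6) is the source of the diffusive scaling.

Choose the environment and the starting point according to $\langle\cdot\rangle$, and choose $s$ uniformly. By (7.1) and (7.6), the lifetime $\zeta_m$ ends before the exit from $(s-\ell,s+\ell)$ with probability at most $CM^{10}\epsilon$. The exit is at the upper end with probability at least $\frac12-o(1)$.

Let $m'=\lfloor M^{11}\epsilon m\rfloor$. Then $2\le m'\le m$ and $m'\le nM^{7-2B}$. By (2.1), the shorter lifetime $\zeta_{m'}$ ends before the exit with probability at most $C/M$. So with probability at least $\frac12-o(1)$, the walk advances by $\ell-w$ within this shorter lifetime.

The starting point is of the form $X_{T_j}$. Condition on $j$, on the path of the probe up to $T_j$, and on the environment in $\{x_1<j\}$. The environment in $\{x_1\ge j\}$ is still i.i.d. The walk just considered is therefore a mixture of translates of walks with a backing. It follows that
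$$\xi(m')\ge\ell-w\ge\tfrac12LM^{-B}.$$
On the other hand, (4.1) gives $\xi(m')\le LM^{-(2B-7)\nu}$. Since $(2B-7)\nu>B$, the two bounds are incompatible for large $n$.

Thus no large $n$ is extremal. This proves Proposition 2.2, and with it Theorem 1.1. ∎
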